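\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}

\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\supp}{\operatorname{supp}}

\title{\large Mixing and Lebesgue spectrum for analytic Hamiltonian systems\\
near an elliptic equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every system of $d\geq2$ harmonic oscillators has arbitrarily small real
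analytic perturbations that are mixing, with countable Lebesgue spectrum, at
finitely many prescribed energies. The energy surfaces are convex spheres, on
which the flow has zero entropy and exactly $d$ closed orbits. Up to one
common analytic time change, these properties can be obtained on all the
energy surfaces around the equilibrium. The proof is an AbC construction
along which spectral measures converge in total variation.
\end{abstract}

\section*{Introduction}

Statistical mechanics pictures a system of weakly coupled oscillators as
mixing on its energy surface. KAM theory rules this out when the integrable
part is non-degenerate. Harmonic oscillators are degenerate, and Katok
\cite{K} showed that they have $C^\infty$-small perturbations that are ergodic
on the energy surfaces. His flows come from the AbC (Approximation by
Conjugation) method of \cite{AK}, which in its usual form gives neither
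analyticity nor mixing.

For rotators, whose energy surfaces are unbounded, Fayad and Saprykina
\cite{FS} constructed analytic perturbations that are topologically weakly
mixing, and others that diffuse at all times. They asked for examples that are
topologically mixing on energy surfaces. They also asked for examples near an
elliptic equilibrium, where they hoped to find smooth topologically weakly
mixing flows on bounded energy surfaces.

In this paper we construct, near such an equilibrium, \emph{analytic} examples
that are \emph{mixing for the Liouville measure}. They even have the same
spectrum as a Bernoulli flow. Here are the precise statements.

\begin{definition}[Countable Lebesgue spectrum]
A flow $T^t$ preserving a finite measure has countable Lebesgue spectrum if the
unitary group $u\mapsto u\circ T^t$, acting on the $L^2$ functions of zero
mean, is isomorphic to the sum of countably infinitely many copies of the
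group of translations of $L^2(\R)$.
\end{definition}

Such a flow is mixing by the Riemann--Lebesgue lemma, hence topologically
mixing if the measure has full support.

Let $D_\rho$ be the open Euclidean ball of radius $\rho$ in $\C^{2d}$, and
$B_\rho=D_\rho\cap\R^{2d}$. Let $C^\omega_\rho$ be the Banach space of bounded
holomorphic functions on $D_\rho$ that are real on $B_\rho$, with the supremum
norm $\|\cdot\|_\rho$. Put
\[
r_j=\tfrac12(x_j^2+y_j^2),\qquad H_\omega=\langle\omega,r\rangle,\qquad
E_H(c)=\{\xi\in B_\rho\mid H(\xi)=c\}.
\]
In the three theorems, $d\geq2$, $\omega\in(0,\infty)^d$ and $\eps>0$ are
arbitrary, and $\rho$ is any radius such that $B_\rho$ contains the ellipsoid
$\{H_\omega\leq2\}$. We call $H\in C^\omega_\rho$ an
\emph{$\eps$-perturbation of $H_\omega$} if $\|H-H_\omega\|_\rho<\eps$, $H$ is
strictly convex on $B_\rho$, $H(0)=0$, and the origin is a non-resonant
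elliptic equilibrium. We always take $\eps$ so small that the $E_H(c)$,
$0<c\leq1$, are spheres.

\begin{Main}\label{thA}
For any $c_1,\dots,c_k\in(0,1]$ there is an $\eps$-perturbation $H$ of
$H_\omega$ whose Hamiltonian flow has countable Lebesgue spectrum on each
$E_H(c_i)$, with respect to the Liouville measure. On each of these surfaces
the flow has zero topological entropy and exactly $d$ closed orbits.
\end{Main}

Theorem \ref{thA} follows from a statement about all the energies at once.

\begin{Main}\label{thB}
There are an $\eps$-perturbation $H$ of $H_\omega$ and $\phi\in C^\omega_\rho$
with $\|\phi-1\|_\rho<\eps$ such that, for every $c\in(0,1]$, the flow of the
Hamiltonian
\[
\frac1\phi\,(H-c)
\]
on its energy surface $E_H(c)$ has countable Lebesgue spectrum, zero
topological entropy and exactly $d$ closed orbits.
\end{Main}

Without any time change, the construction gives convergence to equilibrium in
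the sense of Gibbs in a full neighborhood of the origin.

\begin{Main}\label{thC}
There is an $\eps$-perturbation $H$ of $H_\omega$ whose flow $\Phi^t_H$ is
ergodic for the normalized Liouville measure $\lambda_c$ of $E_H(c)$ for every
$c\in(0,1]$, and such that every absolutely continuous probability measure
$\mu$ on $\{H\leq1\}$ satisfies
\[
(\Phi^t_H)_*\mu\longrightarrow\int\lambda_c\,d(H_*\mu)(c)
\quad\text{weakly as }|t|\to\infty .
\]
\end{Main}

We do not obtain a single analytic Hamiltonian that is mixing, in its own time,
on \emph{every} $E_H(c)$. Passing from Theorem \ref{thB} to Theorem \ref{thA}
requires a correction that vanishes on the chosen surfaces, and analyticity
allows only finitely many of them. We do not know whether this restriction can
be removed.

To our knowledge, these are the first analytic volume preserving mixing flows
of zero entropy on spheres. The case $d=2$ should be compared with the theorem
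of Avila, Fayad, Le Calvez, Xu and Zhang \cite{AFLXZ}: an analytic area
preserving diffeomorphism of the disc with zero topological entropy is never
topologically mixing. In the smooth category, mixing was obtained by
conjugation methods in \cite[\S6]{FK}, and recently on the disc by Wang, Yu and
Zhou \cite{WYZ}, who also announce applications to symplectic balls and Reeb
flows. In the analytic category, AbC constructions gave uniquely ergodic maps
of odd spheres \cite{FK2} and, through the work of Berger \cite{B1,B2} and
Delaporte \cite{D}, transitive and ergodic symplectic maps of the annulus, the
disc and the two-sphere. As observed in \cite{WYZ}, the schemes to which
Berger's principle applies cannot realize mixing.

The proof has two parts. The first is the stretching produced by a time change,
used for analytic mixing on $\T^3$ in \cite{F} and for diffusion in \cite{FS}.
Here the stretching comes from the variation of the period among the closed
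orbits of a periodic approximation. It survives the next change of frequency,
so no Yoccoz pair of frequencies is needed, and $d=2$ is allowed. We deduce
spectral information from square integrable correlations of coboundaries, an
idea taken from \cite{FU,FFK}.

The second part keeps the construction analytic in a fixed complex ball. We
follow Berger's idea \cite{B1,B2} of approximating a conjugacy by an entire map
in action-angle variables, and then deforming the complex structure near the
set where these variables degenerate. With several degrees of freedom this set
has crossings. We cut along a level of the single function $|r_1\cdots r_d|$
and glue back with a splitting theorem of Forstneri\v c \cite{Fo}.

\section{Notations and definitions}

\subsection{General notations}

-- The symplectic form is $\Omega=\sum dx_j\wedge dy_j$. The Hamiltonian
vector field of $H$ is $X_H$, and its flow is $\Phi^t_H$. On $E_H(c)$, the
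Hamiltonian vector field of $(H-c)/\phi$ is $X_H/\phi$, and its Liouville
measure is proportional to $\phi\lambda_c$.

\noindent-- Angles are defined by $x_j-iy_j=\sqrt{2r_j}\,e^{i\theta_j}$. The
torus $\T^d=(\R/2\pi\Z)^d$ acts by the rotations $R_\vartheta$. The flow of
$H_\alpha$ is $R_{t\alpha}$, and we write $X_\alpha$ for its generator. The
set $\{r>0\}$ is the real set where all the $r_j$ are positive.

\noindent-- Let $\Delta=r_1\cdots r_d$ and $\A=(\C/\pi\Z)^d\times\C^d$, with
the form $\sum d\theta_j\wedge dr_j$ and real part $\A_\R$. The formula
$e^{2i\theta_j}=(x_j-iy_j)/(x_j+iy_j)$ defines a holomorphic symplectic map
\[
\Pi_0=(\theta,r):\C^{2d}\setminus\{\Delta=0\}\to\A .
\]

\noindent-- A set is \emph{symmetric} if it is invariant under complex
conjugation. A holomorphic map is \emph{real} if it commutes with complex
conjugation. A property is \emph{generic} if it holds on a dense $G_\delta$
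set.

\noindent-- For a measure preserving flow $T^t$, the spectral measures are
defined by $\langle u\circ T^t,v\rangle=\int e^{it\zeta}d\sigma_{u,v}(\zeta)$,
and $\sigma_u=\sigma_{u,u}$. In total variation norm,
\begin{equation}\label{tv}
\|\sigma_u-\sigma_v\|\leq\|u-v\|_{L^2}\,(\|u\|_{L^2}+\|v\|_{L^2}).
\end{equation}
We identify an absolutely continuous measure with its density.

\subsection{Reparametrized linear flows on the sphere}\label{Ssphere}

Let $S$ be the unit sphere of $\R^{2d}$, with normalized volume $\lambda$. For
a positive $\phi\in C^\infty(S)$, the flow $T^t_{\alpha,\phi}$ of
$X=X_\alpha/\phi$ preserves $\phi\lambda$.

Let $\alpha\in\Q^d$ have positive entries, so that $R_{t\alpha}$ is periodic.
We denote by $\bar\phi$ the average of $\phi$ along this flow. The quotient $N$
of $S\cap\{r>0\}$ by the flow is a manifold of dimension $m=2d-2\geq2$.

Let $\nu\in\Z^d$ be not parallel to $\alpha$. All the orbits of $R_{\ell\nu}$
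in $N$ have the same minimal period $p$. Set
\[
\cA_\ell\phi=\int_0^1\bar\phi\circ R_{u\ell\nu}\,du\quad(\ell\geq0),\qquad
\hat\phi=\cA_p\phi .
\]
Thus $\hat\phi$ is the average of $\phi$ over the two-torus generated by
$\alpha$ and $\nu$. We have $\cA_\ell\phi=\hat\phi$ for $\ell=p,2p,\dots$, and
$\cA_\ell\phi=\hat\phi+O(1/\ell)$ in $C^1$.

A critical point of a function on $N$ is \emph{mild} if, in suitable local
coordinates $z$, the function is
$\mathrm{const}\pm z_1^2\pm\dots\pm z_{m-1}^2\pm z_m^{q+1}$ with
$q\in\{1,2,3\}$. These are the singularities $A_1,A_2,A_3$.

\begin{definition}\label{regular}
A function $\phi\in C^\infty(S)$ is $(\alpha,\nu)$-regular if $d\hat\phi\neq0$
almost everywhere, and all the critical points of $\cA_\ell\phi$ in $N$ are
mild for every $\ell\in[0,\infty)\setminus\{p,2p,\dots\}$.
\end{definition}

\subsection{Charts and models}\label{Smodels}

Our conjugacies need not extend to the complex ball as maps into $\C^{2d}$.
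On a part of the ball we extend only their action-angle expressions.

\begin{definition}\label{chart}
A chart on $D_{\rho'}$ consists of a cover $D_{\rho'}=U\cup V$ by symmetric
open sets, and of maps $\Psi:U\cup B_{\rho'}\to\C^{2d}$ and $\Pi:V\to\A$ such
that
\begin{itemize}
\item $\Psi|_U$ and $\Pi$ are real, holomorphic and symplectic;
\item $\Psi|_{B_{\rho'}}$ is an analytic symplectic embedding into $\R^{2d}$;
\item on $V\cap(U\cup B_{\rho'})$ we have $\Delta\circ\Psi\neq0$ and
$\Pi=\Pi_0\circ\Psi$.
\end{itemize}
\end{definition}

We denote a chart by $\Psi$. The functions $H_\alpha\circ\Psi$ and
$H_\alpha\circ\Pi$ agree on $U\cap V$, so they define a holomorphic function
$H_\alpha^\Psi$ on all of $D_{\rho'}$. It depends linearly on $\alpha$.

From now on $\|\cdot\|=\|\cdot\|_{\rho+1}$ for functions. Fix a small open ball
$\cU$ around $(H_\omega,1)$ in $(C^\omega_{\rho+1})^2$. We take it so small
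that, for $(H,\phi)\in\overline\cU$, the Hessian of $H$ is positive definite
and $\phi>1/2$ on $B_{\rho+1/2}$, while $H(0)<1$ and $H>3/2$ on
$\partial B_\rho$.

\begin{definition}
A model is a triple $(\Psi,\alpha,\phi)$, where $\Psi$ is a chart on some
$D_{\rho'}$ with $\rho'>\rho+1$, the vector $\alpha\in\Q^d$ satisfies
$|\alpha-\omega|<\frac12\min\omega_j$, and $(H^\Psi_\alpha,\phi)\in\cU$.
\end{definition}

Let $H=H_\alpha^\Psi$ be the Hamiltonian of a model. The image of
$B_\rho\cap\{H\leq3/2\}$ under $\Psi$ is open and closed in
$\{H_\alpha\leq3/2\}$, so it is this whole ellipsoid. Let $L_{\alpha,c}$
multiply each pair $(x_j,y_j)$ by $\sqrt{2c/\alpha_j}$. For a function $f$ on
$B_\rho$ and $0<c\leq1$, put
\[
f^c=f\circ\Psi^{-1}\circ L_{\alpha,c}:S\to\C .
\]
The map $\Psi^{-1}\circ L_{\alpha,c}$ sends $\lambda$ to $\lambda_c$, and it
conjugates $T^t_{\alpha,\phi^c}$ to the flow of $X_H/\phi$ on $E_H(c)$.

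The model is \emph{non-isochronous on $[a,1]$} if $\overline{\phi^c}$ is
non-constant for each $c\in[a,1]$. This function is analytic, so its
differential is then nonzero almost everywhere.

Finally, fix a sequence $(f_i)$ dense in $C^\infty(\overline B_\rho,\C)$. Given
$(H,\phi)\in\overline\cU$ with $\min H=0$, put $X=X_H/\phi$ and
\[
\Sigma_{k,c}=\big(\sigma_{Xf_i,Xf_l}\big)_{1\leq i,l\leq k},
\]
where the spectral measures are those of the flow of $X$ on
$(E_H(c),\phi\lambda_c)$. Smooth functions form a core for the generator, so
the $Xf_i$ are dense in the orthogonal complement of the invariant functions.
If all these measures are absolutely continuous, the spectral multiplicity on
that complement is $\sup_k\operatorname{rank}\Sigma_{k,c}(\zeta)$ for almost
every $\zeta$.

\section{Proofs of the main theorems}

We first state four propositions and derive the theorems from them. The first
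two are proved in Section \ref{Sstretch}, and the other two in Section
\ref{Sconj}.

\subsection{The ingredients}

In this subsection $\alpha$ and $\nu$ are as in Section \ref{Ssphere}.

\begin{proposition}\label{Pspec}
Let $\phi_j\to\phi>0$ and $g_j\to g$ in $C^\infty(S)$. Put
$\alpha_j=\alpha+\delta_j\nu$, $X_j=X_{\alpha_j}/\phi_j$ and $X=X_\alpha/\phi$.
Assume one of the following:
\begin{itemize}
\item[$(a)$] $\delta_j=0$ for all $j$, and $d\bar\phi\neq0$ almost everywhere;
\item[$(b)$] $0<\delta_j\to0$, and $\phi$ is $(\alpha,\nu)$-regular.
\end{itemize}
Then the spectral measure of $Xg$ for $T^t_{\alpha,\phi}$ is absolutely
continuous, and the spectral measures of $X_jg_j$ for $T^t_{\alpha_j,\phi_j}$
converge to it in total variation.
\end{proposition}

By polarization, the same holds for the measures $\sigma_{u,v}$. In
particular, for a model that is non-isochronous on $[a,1]$, the map
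$c\mapsto\Sigma_{k,c}$ is continuous from $[a,1]$ to $L^1$.

\begin{proposition}\label{Pgen}
Fix the chart and the frequency $\alpha$ of a model, and fix $\nu$. For generic
$\phi\in C^\omega_{\rho+1}$, the function $\phi^c$ is $(\alpha,\nu)$-regular
for every $c\in(0,1]$.
\end{proposition}

Call a diffeomorphism $\psi$ of $\R^{2d}$ \emph{$\alpha$-admissible} if it is
the time-one map of a smooth time-dependent Hamiltonian that has compact
support in $\{r>0\}$, is $\pi$-periodic in each angle, and is invariant under
$R_{t\alpha}$. Then $H_\alpha\circ\psi=H_\alpha$. We write $[g]$ for the
average of a function $g$ over $\T^d$.

\begin{proposition}\label{Pequi}
Let $g_1,\dots,g_n$ be continuous on $\{H_\alpha\leq1\}$, and let $a,\eta>0$.
There is an $\alpha$-admissible $\psi$ such that, for all $i\leq n$ and
$c\in[a,1]$, the function $[g_i\circ\psi^{-1}]$ is at distance less than
$\eta$ from its mean value in $L^2(\{H_\alpha=c\},\lambda_c)$.
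\end{proposition}

\begin{proposition}\label{Pchart}
Let $\Psi$ be a chart on $D_{\rho'}$, let $\rho''<\rho'$, and let $\psi$ be
$\alpha$-admissible. There are charts $\Psi_j$ on $D_{\rho''}$ such that
\[
\|H_\alpha^{\Psi_j}-H_\alpha^\Psi\|_{\rho''}\to0,\qquad
\Psi_j\to\psi\circ\Psi\ \text{ in }C^\infty(B_{\rho''}).
\]
\end{proposition}

\subsection{The inductive step}

Fix an integer $n_0>4\pi/\min\omega_j$.

\begin{proposition}\label{Pstep}
Let $n\geq n_0$, $k\geq1$ and $\eta>0$. Let $(\Psi,\alpha,\phi)$ be a model
with Hamiltonian $H$, non-isochronous on $[1/n,1]$. There is a model
$(\Psi',\alpha',\phi')$ with Hamiltonian $H'$, non-isochronous on
$[1/(n+1),1]$, such that
\begin{equation}\label{close}
\|H'-H\|+\|\phi'-\phi\|+|\alpha'-\alpha|
+\sup_{c\in[1/n,1]}\|\Sigma'_{k,c}-\Sigma_{k,c}\|_{L^1}<\eta .
\end{equation}
Moreover, there are $T>0$, $k'\geq1$ and a neighborhood $\mathcal V$ of $H'$
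such that, for all $c\in[1/n,1]$:
\begin{itemize}
\item[$(1)$] $\big\|\frac1T\int_0^Tf_i\circ\Phi^t_{H'}\,dt
-\int f_i\,d\lambda_c\big\|_{L^2(\lambda_c)}<1/n$ for $i\leq n$;
\item[$(2)$] $\|D\Phi^T_{H'}\|<e^{T/n}$ on $E_{H'}(c)$;
\item[$(3)$] $\alpha'$ has no resonance of order at most $n$, and every
Hamiltonian in $\mathcal V$ has exactly $d$ closed orbits of energy $c$ and
minimal period at most $n$;
\item[$(4)$] the set of $\zeta$ with $1/n\leq|\zeta|\leq n$ and
$\operatorname{rank}\Sigma'_{k',c}(\zeta)<n$ has measure less than $2^{-n}$.
\end{itemize}
\end{proposition}

\begin{proof}
We change successively the chart, the function $\phi$ and the frequency. Each
change will contribute less than $\eta/3$ to \eqref{close}. Each time we obtain
uniformity in $c$ by applying Proposition \ref{Pspec} along an arbitrary
convergent sequence of energies $c_j\in[1/n,1]$.

\smallskip
\emph{The chart.} Let $\psi$ be given by Proposition \ref{Pequi} for the
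functions $f_i\circ\Psi^{-1}$, $i\leq n$, with $a=1/n$ and accuracy $1/(2n)$.
Let $\Psi_j$ be given by Proposition \ref{Pchart}, with $\rho''>\rho+1$.

The smooth symplectic maps $\psi^{-1}\circ\Psi_j$ also conjugate
$H^{\Psi_j}_\alpha$ to $H_\alpha$, and they converge to $\Psi$. In these
coordinates $\phi$ and the $f_i$ converge smoothly to their old expressions.
So Proposition \ref{Pspec}$(a)$ applies, and the models $(\Psi_j,\alpha,\phi)$
are eventually non-isochronous on $[1/n,1]$. Take $\Psi'=\Psi_j$ with $j$
large. In this chart,
\begin{equation}\label{equi}
\Big\|[f_i^c]-\int f_i^c\,d\lambda\Big\|_{L^2(\lambda)}<\frac1{2n}
\qquad(i\leq n,\ c\in[1/n,1]).
\end{equation}

\emph{The time change.} Expand the $f_i^c$ in Fourier series for the action of
$\T^d$. Choose $M\geq n$ so large that the modes $l\in\Z^d$ with $|l|>M$
contribute less than $1/(2n)$ in $L^2$, for $i\leq n$ and $c\in[1/n,1]$. We
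also require $M\geq(n+1)|\omega|$. Choose $\nu\in\Z^d$, not parallel to
$\alpha$, with $\langle l,\nu\rangle\neq0$ for $0<|l|\leq M$.

By Proposition \ref{Pgen} there is $\phi'$ arbitrarily close to $\phi$ such
that $(\phi')^c$ is $(\alpha,\nu)$-regular for all $c\in(0,1]$. By Proposition
\ref{Pspec}$(a)$, the change in $\Sigma_{k,c}$ is arbitrarily small.

\smallskip
\emph{The frequency.} Put $\alpha'=\alpha+\delta\nu$ with $\delta>0$ small and
rational. The Hamiltonian changes by $\delta H_\nu^{\Psi'}$, and the functions
$f_i^c$, $(\phi')^c$ change by $O(\delta)$ in $C^\infty(S)$. Proposition
\ref{Pspec}$(b)$ completes the proof of \eqref{close}.

Let $T$ be the minimal period of $R_{t\alpha'}$. It tends to infinity as
$\delta\to0$. For small $\delta$ we have $\langle l,\alpha'\rangle\neq0$ for
$0<|l|\leq M$, and with \eqref{equi} this gives $(1)$. Property $(2)$ holds
since $\Phi^T_{H'}=\id$.

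The $d$ circles in the coordinate planes have periods $2\pi/\alpha'_j<n$.
Another closed orbit of period at most $n+1$, or a degenerate iterate of such a
period, would give a resonance of order at most $M$. Hence $(3)$ follows from
the implicit function theorem and compactness.

We now check non-isochronicity. By regularity and compactness, there is
$\kappa>0$ such that the average of $(\phi')^c$ over the two-torus has ratio
$\max/\min\geq1+\kappa$, for all $c\in[1/(n+1),1]$ and all small $\delta$. The
circle generated by $\alpha'$ lies in this two-torus. So the average $\chi_c$
of $(\phi')^c$ over that circle also has $\max/\min\geq1+\kappa$.

It remains to prove $(4)$. Let $N'$ be the quotient manifold associated with
$\alpha'$. The orbit of the new flow above $z\in N'$ is closed, with period
$T\chi_c(z)$. The unitary group of the flow is therefore the sum, over
$q\in\Z$, of the multiplications by $\exp(2\pi iqt/(T\chi_c))$ on $L^2(N')$.
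Almost every value of $\chi_c$ is regular, and its regular fibers have
dimension $m-1\geq1$. So for $q\neq0$ the $q$-th summand has infinite
multiplicity at almost every point of the interval $2\pi q/(T\chi_c(N'))$.

Consecutive intervals overlap when $|q|>1/\kappa$. Since $T\to\infty$, they
cover $\{|\zeta|\geq1/n\}$ for small $\delta$. Fix such a $\delta$. Then for
each $c$, property $(4)$ holds for all large $k'$. The rank is lower
semicontinuous, so $(4)$ is an open condition on $\Sigma'_{k',c}\in L^1$. By
continuity in $c$ and compactness, one $k'$ serves for all $c\in[1/n,1]$.
\end{proof}

\subsection{The construction for Theorems \ref{thA} and \ref{thB}}

\begin{proof}[Proof of Theorem \ref{thB}]
Start with the identity chart on $D_{\rho+2}$, a rational vector close to
$\omega$, and a function close to $1$ given by Proposition \ref{Pgen}. Apply
Proposition \ref{Pstep} for $n=n_0,n_0+1,\dots$, with parameters $k_n$ and
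$\eta_n$. Take $k_n$ larger than $n$ and than all the integers $k'$ produced
earlier.

The conclusions $(1)$--$(4)$ of one step survive small changes of the
Hamiltonian, of the frequency, and of $\Sigma'_{k',c}$ in $L^1$, uniformly in
$c\in[1/n,1]$. We can thus let $\eta_n$ decrease so fast that the models
converge to some $(H,\phi)\in\cU$, the frequencies converge, each
$\Sigma_{k,c}$ converges in $L^1$, and the limits satisfy $(1)$--$(4)$ for
every $n\geq n_0$.

Fix $c\in(0,1]$. For each $t$, the correlations of the approximating flows
converge to those of the flow of $X=X_H/\phi$. So the $L^1$ limits just
obtained are the matrices $\Sigma_{k,c}$ of $(H,\phi)$.

By $(1)$, $\Phi^t_H$ is ergodic on $E_H(c)$, and so is its time change. Hence
the $Xf_i$ are dense among the $L^2$ functions of zero mean, on which the
spectrum is therefore absolutely continuous. By $(4)$ and the Borel--Cantelli
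lemma, the multiplicity is infinite at almost every $\zeta\in\R$. This is
countable Lebesgue spectrum.

By $(2)$, the topological entropy of $\Phi_H^t$ on $E_H(c)$ is at most
$(2d-1)/n$ for all large $n$, so it vanishes. The same holds for the time
change, by Abramov's formula and the variational principle. By $(3)$ there are
exactly $d$ closed orbits.

Each approximating Hamiltonian has minimum value $0$, and its frequency vector
at the minimum is that of the model. Thus $\min H=0$, and by $(3)$ the minimum
is a non-resonant elliptic equilibrium. A small translation brings it to the
origin. If $\cU$ is small enough, the required bounds hold on $D_\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
Choose a real polynomial $P$ with $P(0)=P'(0)=0$, $P(c_i)=0$ and $P'(c_i)=1$.
Take $(H,\phi)$ from Theorem \ref{thB} with a much smaller $\eps$, and set
\[
\tilde H=H+P(H)\Big(\frac1\phi-1\Big).
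\]
Since $\tilde H-H=O(|\xi|^4)$, this is an $\eps$-perturbation of $H_\omega$. On
the sphere $E_H(c_i)$ we have $\tilde H=c_i$ and $d\tilde H=dH/\phi$. So
$E_{\tilde H}(c_i)=E_H(c_i)$, and $X_{\tilde H}=X_H/\phi$ on this surface.
\end{proof}

\subsection{The construction for Theorem \ref{thC}}

\begin{proof}[Proof of Theorem \ref{thC}]
Fix a small $b>0$. To each Hamiltonian $H$ of the construction associate
$\tilde H=H+bH^2$ and the functions
\[
C_{il}(t)=\int_{\{H\leq1\}}(X_Hf_i)\circ\Phi^t_{\tilde H}\cdot
f_l\,H(1-H)\,d\xi .
\]
Suppose that $H=H_\alpha$ in some smooth symplectic coordinates. There
$\Phi^t_{\tilde H}=R_{t(1+2bH)\alpha}$, and the radial field
$Y=\xi\cdot\partial_\xi$ satisfies
\[
Y(f_i\circ\Phi^t_{\tilde H})=(Yf_i)\circ\Phi^t_{\tilde H}
+4btH\,(X_Hf_i)\circ\Phi^t_{\tilde H}.
\]
Multiply by $f_l(1-H)$ and integrate by parts. This gives
$|C_{il}(t)|\leq C/|t|$, where $C$ depends only on $b$, $\omega$ and the $C^1$
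norms of $f_i,f_l$ in these coordinates.

These norms stay bounded during the change of chart in Proposition \ref{Pstep},
if we use the coordinates $\psi^{-1}\circ\Psi_j$. They also stay bounded during
the change of frequency. So we may add to the $n$-th step the requirement that
the $C_{il}$, $i,l\leq n$, change by less than $\eta_n$ uniformly on $\R$. For
the limit Hamiltonian we then have $C_{il}(t)\to0$ as $|t|\to\infty$.

The functions $f_lH(1-H)$ are dense in $L^2(\{H\leq1\})$. By ergodicity on each
surface, the $X_Hf_i$ are dense in the orthogonal complement of the functions
of $H$. Hence, for every $f\in L^2$, $f\circ\Phi^t_{\tilde H}$ converges weakly
to the conditional expectation of $f$ given $H$. This proves the theorem for
$\tilde H$ and for measures with square integrable density. The general case
follows by approximation in $L^1$.
\end{proof}

\section{Stretching}\label{Sstretch}

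\subsection{Stretching and correlations}

Write $T^t=T^t_{\alpha,\phi}$, where for the moment $\alpha$ is arbitrary. Then
$T^t\xi=R_{\tau\alpha}\xi$, where $\tau=\tau(t,\xi)$ is defined by
$\int_0^\tau\phi(R_{u\alpha}\xi)\,du=t$. The stretching is measured by the
one-form
\[
\Gamma_t(\xi)=\int_0^{\tau(t,\xi)}d(\phi\circ R_{u\alpha})(\xi)\,du .
\]

\begin{lemma}\label{Lparts}
For $g,h\in C^1(S)$ and $t\geq1$,
\[
\Big|\int_S(Xg)\circ T^t\cdot h\,d\lambda\Big|
\leq C\int_{\supp h}\frac{t}{t+|\Gamma_t|^2}\,d\lambda ,
\]
where $C$ depends only on upper bounds for $|\alpha|$, $\|\phi\|_{C^2}$,
$1/\min\phi$, $\|g\|_{C^1}$ and $\|h\|_{C^1}$.
\end{lemma}

\begin{proof}
Differentiating the definition of $\tau$ gives
$d\tau=-\Gamma_t/(\phi\circ T^t)$. The rotations are isometries, so
$|\Gamma_t|\leq Ct$, and then $|\nabla\Gamma_t|\leq Ct$. By the chain rule,
\begin{equation}\label{chain}
(Xg)\circ T^t\cdot\Gamma_t=d(g\circ R_{u\alpha})\big|_{u=\tau}-d(g\circ T^t),
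\end{equation}
and the first term on the right is bounded. Identify forms with vectors, and
put $W=h\,\Gamma_t/(t+|\Gamma_t|^2)$. Then
\[
|\Gamma_t(W)-h|+|W|+|\operatorname{div}W|\leq\frac{Ct}{t+|\Gamma_t|^2},
\]
and the left side vanishes outside $\supp h$. Evaluate \eqref{chain} on $W$ and
integrate, using
$\int d(g\circ T^t)(W)\,d\lambda=-\int g\circ T^t\operatorname{div}W\,d\lambda$.
\end{proof}

\begin{lemma}\label{Lsub}
Let $w\in C^\infty(N)$, and let $z_0$ be a regular point or a mild critical
point of $w$. There are a neighborhood $O$ of $z_0$ and a constant $C$ such
that every $\tilde w$ sufficiently $C^4$-close to $w$ near $\overline O$
satisfies
\[
\int_O\frac{dz}{1+t|d\tilde w|^2}\leq Ct^{-2/3}\qquad(t\geq1).
\]
\end{lemma}

\begin{proof}
At a regular point this is clear. At a mild point, start from the normal form
and take $\partial_1\tilde w,\dots,\partial_{m-1}\tilde w,z_m$ as new
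coordinates. In them, the $q$-th derivative of $\partial_m\tilde w$ with
respect to the last variable is bounded away from zero. A function of one
variable with this property is smaller than $\kappa$ in modulus on a set of
length $O(\kappa^{1/q})$. So for $\kappa\leq1$,
\[
\operatorname{vol}\{|d\tilde w|\leq\kappa\}
\leq C\kappa^{m-1+1/q}\leq C\kappa^{4/3}.
\]
Summing over the scales $\kappa=2^it^{-1/2}$, $i\geq0$, gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pspec}]
Let $O$ be the subset of $S\cap\{r>0\}$ where $d\bar\phi\neq0$ in case $(a)$,
and where $d\hat\phi\neq0$ in case $(b)$. It is open, has full measure, and is
invariant under $R_{t\alpha}$. For an invariant cut-off function
$\chi\in C_c^\infty(O)$ we have $X(\chi g)=\chi Xg$, and this can be made
arbitrarily close to $Xg$ in $L^2$. By \eqref{tv}, it is therefore enough to
treat the case $g_j=g\in C^\infty_c(O)$.

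Let $C_j(t)$ be the autocorrelation of $X_jg$ for the $j$-th flow. We claim
that
\begin{equation}\label{decay}
|C_j(t)|\leq Ct^{-2/3}\qquad\text{for all }t\geq1\text{ and all large }j .
\end{equation}
The $C_j$ are uniformly bounded, satisfy $C_j(-t)=\overline{C_j(t)}$, and
converge pointwise to the autocorrelation of $Xg$. So \eqref{decay} implies
convergence in $L^2(\R)$. By Plancherel's theorem, the spectral measures and
their limit have densities, which converge in $L^2$. The densities are
nonnegative and their integrals $C_j(0)$ converge to that of the limit. Hence
they converge in $L^1$, as required.

We prove \eqref{decay} using Lemma \ref{Lparts}, with
$h=\overline{X_{\alpha_j}g}$. All constants below are independent of $j$, and
we write $\delta=\delta_j$. Since $R_{t\alpha}$ is periodic,
\[
\phi_j-\bar\phi_j=X_\alpha b_j=X_{\alpha_j}b_j-\delta X_\nu b_j
\]
for a sequence $b_j$ bounded in $C^\infty(S)$. So for every constant
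$\tau\geq0$,
\begin{equation}\label{aver}
\int_0^\tau\phi_j\circ R_{u\alpha_j}\,du
=\tau\,\cA_{\delta\tau}\phi_j+O(1+\delta\tau)\qquad\text{in }C^1(S).
\end{equation}
Note also that $\tau(t,\xi)$ is comparable to $t$.

In case $(a)$, \eqref{aver} gives $\Gamma_t=\tau\,d\bar\phi_j+O(1)$. So
$|\Gamma_t|\geq t/C$ on $\supp g$ for large $t$, and $C_j(t)=O(1/t)$. In case
$(b)$ we put $s=\delta t$ and distinguish two ranges of time.

\smallskip
\emph{The range $s\geq s_1$.} By \eqref{aver},
$\Gamma_t/\tau=d\hat\phi_j+O(1/s+\delta)$. Fix $s_1$ large. For large $j$ we
get $|\Gamma_t|\geq t/C$ on $\supp g$, and again $C_j(t)=O(1/t)$.

\smallskip
\emph{The range $s\leq s_1$.} Consider
\[
F_j(s,w,\xi)=w\,\cA_{sw}\phi_j(\xi)=\int_0^w\bar\phi_j(R_{su\nu}\xi)\,du .
\]
Its derivative in $w$ is bounded above and below by positive constants. Let
$w=w_{j,s}(\xi)$ solve $F_j=1$, and define $F$ and $w_s$ in the same way from
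$\phi$. These functions are smooth in $(s,\xi)\in[0,s_1]\times S$ and invariant
under $R_{t\alpha}$, and $w_{j,s}\to w_s$ in $C^\infty$.

By \eqref{aver}, $t=tF_j(s,\tau/t,\xi)+O(1)$, so $\tau/t=w_{j,s}+O(1/t)$.
Using \eqref{aver} once more,
\[
\Gamma_t=t\,d_\xi F_j(s,w_{j,s},\xi)+O(1)
=-t\,\partial_wF_j\;dw_{j,s}+O(1).
\]
It follows that
\begin{equation}\label{gw}
\frac t{t+|\Gamma_t|^2}\leq\frac C{1+t|dw_{j,s}|^2}.
\end{equation}

Fix $s\in[0,s_1]$ and $\xi_0\in\supp g$, and put $w^*=w_s(\xi_0)$ and
$\ell=sw^*$. Then
\[
F(s,w^*,\xi)-F(s,w_s(\xi),\xi)
=w^*\big(\cA_\ell\phi(\xi)-\cA_\ell\phi(\xi_0)\big).
\]
So $w_s-w^*$ is the product of $\cA_\ell\phi-\cA_\ell\phi(\xi_0)$ by a smooth
negative function. Such a factor preserves regular points. It also preserves
mild critical points, since it can be absorbed in the coordinates of the normal
form.

If $\ell\in\{p,2p,\dots\}$, then $\cA_\ell\phi=\hat\phi$ is regular at $\xi_0$.
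Otherwise, Definition \ref{regular} says that $\xi_0$ is regular or mild for
$\cA_\ell\phi$. In both cases Lemma \ref{Lsub} applies to $w_s$ at the image of
$\xi_0$ in $N$. By compactness of $[0,s_1]\times\supp g$, the integral of
\eqref{gw} over $\supp g$ is $O(t^{-2/3})$ for all large $j$. This proves
\eqref{decay}.
\end{proof}

\subsection{Genericity of regular time changes}

\begin{proof}[Proof of Proposition \ref{Pgen}]
We use transversality in the following form. Let $\Lambda_z$ be a smooth family
of continuous linear surjections from a Banach space to a finite dimensional
space. Let $\mathcal Z$ be a closed finite union of submanifolds of the target,
whose codimensions exceed the dimension of the parameter $z$. Then a generic
$\phi$ satisfies $\Lambda_z\phi\notin\mathcal Z$ for all $z$. Indeed, over a
compact set of parameters the condition is open. It is dense by Sard's theorem,
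applied along a finite dimensional subspace on which all these $\Lambda_z$ are
onto.

For each $c$, the functions $\phi^c$ are dense in $C^\infty(S,\R)$, because
$C^\omega_{\rho+1}$ contains the real polynomials. So surjectivity can be
checked with smooth functions.

Take points $\xi_0,\xi_1,\xi_2\in S$ on distinct orbits of $\T^d$. The map
\[
\phi\mapsto\big(\widehat{\phi^c}(\xi_1)-\widehat{\phi^c}(\xi_0),\
\widehat{\phi^c}(\xi_2)-\widehat{\phi^c}(\xi_0)\big)\in\R^2
\]
is onto, and it depends on one parameter $c$. So generically no
$\widehat{\phi^c}$ is constant. By analyticity, $d\widehat{\phi^c}\neq0$ almost
everywhere.

Next consider the map that sends $\phi$ to the $4$-jet of $\cA_\ell\phi^c$ at
$z\in N$, in local coordinates, for $\ell\notin\{p,2p,\dots\}$. It is onto if
$\ell=0$. If $\ell>0$, a linear form vanishing on its image is a distribution
$\mathcal D$ supported at $z$ such that $\mathcal D(\cA_\ell v)=0$ for all
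$v\in C_c^\infty(N)$. Taking $v=X_\nu u$, we get
$\mathcal D(u\circ R_{\ell\nu})=\mathcal D(u)$ for all $u\in C_c^\infty(N)$.
Since $R_{\ell\nu}z\neq z$, this forces $\mathcal D=0$. So the map is onto.

The $4$-jets that are critical and not mild form a closed semialgebraic set of
codimension $m+3$. Indeed, criticality imposes $m$ conditions, and either
corank at least two or type $A_q$ with $q\geq4$ imposes three more (see
\cite{AGV}). There are only $m+2$ parameters $(z,\ell,c)$, so the proposition
follows.
\end{proof}

\section{Conjugacies}\label{Sconj}

\subsection{Smooth conjugacies}

We use Katok's Basic Lemma \cite{K}: \emph{in a connected symplectic manifold,
let $F_1,\dots,F_k$ and $F'_1,\dots,F'_k$ be two families of pairwise disjoint
compact sets, with $\operatorname{vol}F_i=\operatorname{vol}F_i'$. Then there
are compactly supported Hamiltonian diffeomorphisms $\psi$ for which all the
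volumes of $\psi(F_i)\triangle F'_i$ are arbitrarily small.} By regularity of
the measure, the same holds for two finite measurable partitions of a manifold
of finite volume.

\begin{proof}[Proof of Proposition \ref{Pequi}]
Let $G\subset\T^d$ be the closed group generated by the circle $\R\alpha$ and
by $\{0,\pi\}^d$. The quotient
\[
N_0=(\{H_\alpha=1\}\cap\{r>0\})/G
\]
is a connected symplectic manifold of finite volume. As a measure space it is
the product of the torus $\T^d/G$ and an open simplex of actions.

The $G$-averages of the functions $g_i(\sqrt c\,\cdot)$, $c\in[a,1]$, form a
compact subset of $L^2(N_0)$. So they can all be approximated, as well as we
wish, by uniformly bounded functions that are constant on the atoms of one
finite partition. Choose a second partition with atoms of the same volumes,
each of them the product of a subset of $\T^d/G$ and the whole simplex. A
function that is constant on the atoms of the second partition has a constant
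average over the torus.

Let $\psi_0$ be given by the Basic Lemma for these two partitions. After
composition with $\psi_0^{-1}$, the torus averages of all our functions are as
close to their mean values in $L^2$ as we wish.

Lift the Hamiltonian of $\psi_0$ to $\{H_\alpha=1\}$, and extend it by
homogeneity of degree two in $\xi$. Multiply it by a function of $H_\alpha$
that has compact support in $(0,\infty)$ and equals $1$ near $[a,1]$. The
time-one map $\psi$ is $\alpha$-admissible. After rescaling, it covers $\psi_0$
on each level $c\in[a,1]$, so it has the required property.
\end{proof}

\subsection{Entire approximation in action-angle variables}

An $\alpha$-admissible $\psi$ induces a compactly supported diffeomorphism of
$\A_\R$, which we also denote by $\psi$. Let $h$ be its Hamiltonian, and let
$\eta>0$ be any number such that $\Delta>8\eta$ on the support of $h$. The next
lemma is a version of the approximation theorem of \cite{B1}.

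\begin{lemma}\label{Lentire}
There are real holomorphic symplectic automorphisms $\Theta_j$ of $\A$,
preserving $H_\alpha$, such that $\Theta_j\to\psi$ in
$C^\infty_{loc}(\A_\R)$, and $\Theta_j\to\id$ locally uniformly on
$\A\cap\{|\Delta|<3\eta\}$.
\end{lemma}

\begin{proof}
Approximate $h$ in $C^\infty_{loc}([0,1]\times\A_\R)$ by real trigonometric
polynomials $P_j$ with modes in $2\Z^d\cap\alpha^\perp$ and with coefficients
polynomial in $(t,r)$. Choose $\chi\in C_c^\infty((7\eta,\infty))$ equal to $1$
on $\Delta(\supp h)$. The entire functions
\[
\chi_n(\zeta)=\sqrt{n/\pi}\int\chi(u)\,e^{-n(\zeta-u)^2}du
\]
converge to $\chi$ in $C^\infty(\R)$. They converge uniformly to $0$ for
$|\zeta|\leq3\eta$, because there
$\operatorname{Re}(\zeta-u)^2\geq7\eta^2$ for $u\in\supp\chi$.

If $n_j$ grows fast enough, $h_j=\chi_{n_j}(\Delta)P_j$ converges to $h$ in
$C^\infty_{loc}$ on the real domain, and to $0$ locally uniformly on
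$\{|\Delta|<3\eta\}$. So the time-one maps of the $h_j$ are eventually defined
near any compact subset of either set, and they have the two required limits.

It remains to replace these maps by automorphisms. At each time, $h_j$ is a
finite sum of a function of $r$ and of terms
$a(r)\cos(\langle l,\theta\rangle+b)$, where $a$ is real entire, $b\in\R$ and
$0\neq l\in2\Z^d\cap\alpha^\perp$. Up to sign, such a term is the Poisson
bracket of $\sin(\langle l,\theta\rangle+b)$ with a real entire function $v(r)$
satisfying $\langle l,\nabla v\rangle=a$.

The flows of the functions of $r$, and of these sines, are shears. They are
defined on all of $\A$, are real and symplectic, and preserve $H_\alpha$.
Freeze the time on short intervals, and apply the product formulas for the flow
of a sum and of a bracket \cite[\S4.8]{Fo2}. This approximates the time-one map
of $h_j$ by compositions of shears, uniformly on the compact subsets of its
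open domain of definition. Cauchy's estimates and a diagonal choice finish the
proof.
\end{proof}

\subsection{Gluing}

We use the following case of \cite[Theorem 4.1]{Fo}. \emph{Let $K_1,K_2$ be
compact sets whose union is a closed ball in $\C^{2d}$, with
\begin{equation}\label{sep}
\overline{K_1\setminus K_2}\cap\overline{K_2\setminus K_1}=\emptyset .
\end{equation}
Let $\gamma_j$ be injective holomorphic maps that converge uniformly to the
identity on a neighborhood of $K_1\cap K_2$. Then for large $j$ there are
injective holomorphic maps $u_j$ and $v_j$, converging uniformly to the
identity on fixed neighborhoods of $K_1$ and $K_2$ respectively, such that
$\gamma_j\circ u_j=v_j$ on a fixed neighborhood of $K_1\cap K_2$.}

\begin{lemma}\label{Lsplit}
If $K_1,K_2$ are symmetric, their union is centered at the origin, and the
$\gamma_j$ are real and symplectic, then $u_j$ and $v_j$ can be taken real and
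symplectic.
\end{lemma}

\begin{proof}
We drop the index $j$, and shrink the neighborhoods finitely many times,
independently of $j$. The equation $\gamma\circ u=v$ is preserved if $u$ and
$v$ are composed on the right with the same map.

Let $\iota$ be complex conjugation. Since $\gamma$ is real, the maps
$u^{-1}\iota u$ and $v^{-1}\iota v$ agree near $K_1\cap K_2$. They define an
antiholomorphic involution $\iota'$ near the closed ball, which tends to
$\iota$. The holomorphic map $\beta=\frac12(\id+\iota\iota')$ tends to the
identity and satisfies $\beta\iota'=\iota\beta$. So $u\beta^{-1}$ and
$v\beta^{-1}$ are real, and we may assume that $u$ and $v$ are.

Since $\gamma$ is symplectic, $u^*\Omega$ and $v^*\Omega$ agree near
$K_1\cap K_2$. They define a closed real holomorphic form $\Omega'$ on a
slightly larger ball, which tends to $\Omega$. Moser's argument, with the
radial primitive of $\Omega'-\Omega$, gives a real holomorphic map $\beta'$
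that tends to the identity and satisfies $\beta'^*\Omega'=\Omega$. Replace
$u,v$ by $u\beta',v\beta'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pchart}]
We may add to $V$ all the points of $U$ where $\Delta\circ\Psi\neq0$, putting
$\Pi=\Pi_0\circ\Psi$ there. Then
\[
Z=D_{\rho'}\setminus V=\{\xi\in U\mid\Delta(\Psi(\xi))=0\}
\]
is closed in $D_{\rho'}$. Let $K$ be the closed ball of some radius between
$\rho''$ and $\rho'$. Choose a symmetric open set $U_1\Subset U$ that contains
the compact set $Z\cap K$.

The function $\Delta\circ\Psi$ does not vanish on $\partial U_1\cap K$. Take
$\eta$ as in Lemma \ref{Lentire}, and so small that
$|\Delta\circ\Psi|>3\eta$ on this set. Define
\[
K_1=\{\xi\in K\cap U_1\mid|\Delta(\Psi(\xi))|\leq2\eta\},\qquad
K_2=K\setminus\{\xi\in U_1\mid|\Delta(\Psi(\xi))|<\eta\}.
\]
These sets are compact and symmetric, cover $K$, and satisfy \eqref{sep}.
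Moreover $K_1\subset U$, $K_2\subset V$, and $\Pi(K_1\cap K_2)$ is a compact
subset of $\A\cap\{|\Delta|<3\eta\}$.

Let $\Theta_j$ be given by Lemma \ref{Lentire}. The map $\Pi$ is a local
biholomorphism. So for large $j$ there is a unique map $\gamma_j$ close to the
identity on a fixed neighborhood of $K_1\cap K_2$ such that
\[
\Theta_j\circ\Pi\circ\gamma_j=\Pi .
\]
It is real, symplectic and injective, and it tends to the identity. Let
$u_j,v_j$ be given by Lemma \ref{Lsplit}. Let $U',V'$ be the intersections with
$D_{\rho''}$ of small symmetric neighborhoods of $K_1,K_2$, and put
\[
\Psi_j=\Psi\circ u_j\ \text{ on }U',\qquad
\Pi_j=\Theta_j\circ\Pi\circ v_j\ \text{ on }V'.
\]
The second map is well defined because $\Theta_j$ is entire. On $U'\cap V'$,
\[
\Pi_j=\Theta_j\circ\Pi\circ\gamma_j\circ u_j=\Pi\circ u_j=\Pi_0\circ\Psi_j .
\]

It remains to define $\Psi_j$ at the real points of $V'$. There $\Pi_j$
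converges smoothly to $\Pi_0\circ\psi\circ\Psi$, and $\psi\circ\Psi$ takes
values in a compact subset of $\{r>0\}$. On $\{r>0\}$ the map $\Pi_0$ is a
finite covering of its image. Let $\Psi_j$ be the lift of $\Pi_j$ that is close
to $\psi\circ\Psi$.

At the real points of $U'$ we have $\psi\circ\Psi=\Psi$, by the choice of
$\eta$. So on the overlap the two definitions of $\Psi_j$ are nearby lifts of
the same map, and they agree. Thus $\Psi_j\to\psi\circ\Psi$ smoothly on the
real ball. The formulas hold on a neighborhood of $\overline B_{\rho''}$, so
$\Psi_j$ embeds $B_{\rho''}$ for large $j$. We have obtained charts on
$D_{\rho''}$.

Finally, since $\Theta_j$ preserves $H_\alpha$,
\[
H_\alpha^{\Psi_j}=H_\alpha^\Psi\circ u_j\ \text{ on }U',\qquad
H_\alpha^{\Psi_j}=H_\alpha^\Psi\circ v_j\ \text{ on }V'.
\]
Both converge uniformly to $H_\alpha^\Psi$, however large $\Theta_j$ is on the
complex domain.
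\end{proof}

\end{document}
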